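# Unique ergodicity of the stochastic 2D Euler equations with arbitrarily weak friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler equations on the two-dimensional torus with linear friction $\alpha>0$, additive Gaussian noise and no viscosity. For every $\alpha>0$ and an explicit class of noises of arbitrary strength, we prove that there is exactly one invariant measure and that the law of every bounded-vorticity solution converges to it. The class contains noises acting on finitely many Fourier modes, and it contains one noise that works for all $\alpha$ at once. For additive forcing, uniqueness was previously known only for large friction.

## 1. Introduction

On $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ consider

$$d\omega+(u\cdot\nabla\omega+\alpha\omega)\,dt=f\,dt+dW,\qquad u=\mathcal K\omega:=J\nabla\Delta^{-1}\omega. \tag{1}$$

Here $J$ is rotation by $\pi/2$, $f\in C^2$ is a deterministic mean-zero force, and

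$$W_t(x)=\sum_{k\in\mathbb Z^2_+}q_k\big(B_k(t)\cos k\cdot x+B'_k(t)\sin k\cdot x\big).$$

The set $\mathbb Z^2_+$ contains one vector from each pair $\pm k\ne0$, and the $B_k,B'_k$ are independent Brownian motions. The state space is the Yudovich class $L^\infty_0$ of bounded mean-zero vorticities, with the Borel sets of the $H^{-1}$ norm.

Flandoli, Grotto and Luo [FGL] ask about ergodicity and convergence to equilibrium for (1) with cylindrical noise, where even uniqueness of solutions is unknown. For function-valued noise, (1) defines a Markov process. Proving that it has a unique invariant measure which attracts every solution is a problem posed by Shirikyan; see [KTW, §1.3]. Constantin, Glatt-Holtz and Vicol [CGV] described the ergodic theory of this equation as "far from reach".

### Previous results

- Unique ergodicity is known when (1) has viscosity [FM, EMS, HM] or fractional dissipation of any positive order [CGV]. It is also known for the damped Euler–Voigt regularization [GMR].
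- For (1) with smooth noise and any $\alpha>0$, Bessaih and Ferrario [BF] proved that an invariant measure exists on $L^\infty$.
- Bai, Feng and Zhao [BFZ] proved uniqueness and exponential mixing for bounded noise and **sufficiently large** $\alpha$.
- Karlsen, Tang and Wang [KTW] proved uniqueness for multiplicative noise, under a strong damping–noise condition that makes solutions decay.

### The new result

We remove the condition on the friction. Fix $\beta\in(0,1)$ and $0<c_-\le c_+$, and put

$$Q_k=|k|^{-1}\exp\big(-(\log|k|)^\beta\big).$$

The hypotheses are

$$\text{(U)}\quad \|f\|_{C^2}\le c_+\ \text{ and }\ 0\le q_k\le c_+Q_k\ \text{ for all }k,$$

$$(\mathrm L_N)\quad q_k\ge c_-Q_k\ \text{ for }|k|\le N .$$

**Theorem 1.** *For every $\alpha>0$ there is a finite $N_*=N_*(\alpha,\beta,c_-,c_+)$ such that (U) and $(\mathrm L_{N_*})$ imply the following.*

*(a) Equation (1) has exactly one invariant probability measure $\mu$ on $L_0^\infty$.*

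*(b) For every $\omega_0\in L_0^\infty$, $\mathbb E\varphi(\omega_t)\to\int\varphi\,d\mu$ as $t\to\infty$. Here $\varphi$ is any bounded measurable function that is continuous in $H^{-1}$ or uniformly continuous in $L^\infty$.*

*(c) The measure $\mu$ is carried by continuous vorticities with $C^1$ velocity, and $\int\|\nabla u\|_\infty^p\,d\mu<\infty$ for all $p<\infty$.*

**Corollary 2.**

*(i) If $q_k\asymp Q_k$, then (a)–(c) hold for every $\alpha>0$, every $f$ and every noise amplitude.*

*(ii) Fix $\alpha,\varepsilon>0$, a force $f$, and any noise with $q_k=O(|k|^{-1-\gamma})$ for some $\gamma>0$, possibly zero. One can add an independent noise on finitely many modes, of size $O(\varepsilon)$ in the supremum norm, so that (a)–(c) hold.*

*(iii) Assume the hypotheses of Theorem 1 and $\sum|k|^6q_k^2<\infty$. Let $\mu_\nu$ be an invariant measure of (1) with viscosity $\nu\Delta\omega$ added. Then $\mu_\nu\to\mu$ weakly on $H^{-1}$ as $\nu\to0$.*

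Previously the limit in (iii) was known to exist along subsequences [BF2].

We do not prove a rate of convergence. The lower bound $(\mathrm L_{N_*})$ is essential to our method, so we do not cover a fixed small set of forced modes, or every smooth nondegenerate noise. The cylindrical noise of [FGL] is not covered either.

### Method

There are two new estimates.

First, any positive friction gives bounds on $\|\nabla u\|_\infty$ that are uniform in time (Proposition 5). The usual double-exponential estimate is needed only for recently injected vorticity.

Second, in $H^{-1}$ the difference of two solutions is damped and transported by the flow $X$, up to a compact term. Transport multiplies the energy of a short wave by $|DX_{0,T}(x)v|^{-2}$, where $v$ is the unit vector along its crests. For small $\alpha$ this factor can far exceed $e^{2\alpha T}$. However, for $A\in SL_2(\mathbb R)$ the average of $|Av|^{-2}$ over unit vectors is exactly $1$. Proposition 7 shows that the noise reproduces this averaging for each fixed $v$, up to a subexponential factor, although the flow is generated by the vorticity it transports.

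We then conclude by asymptotic coupling, in the tradition of [EMS, HM, GMR, KS]. Negative moments of the Jacobian were used to control $H^{-\delta}$ norms of passive scalars by Bedrossian, Flynn and Punshon-Smith [BFP]; see [ACF] for weakly active scalars. The positivity in the proof of Lemma 8 is analogous to that in Wegner's estimate, and the restart in the proof of Proposition 7 is the device of Pliss times.

## 2. Preliminaries

We assume (U) throughout. Unless stated otherwise, constants depend only on $\alpha,\beta,c_\pm$. We normalize Lebesgue measure on $\mathbb T^2$ and write $\|g\|_{-1}=\|\mathcal Kg\|_2$. The Fourier projection onto $|k|\le N$ is $\Pi_N$, and $\Pi_N^\perp=1-\Pi_N$.

**Moduli of continuity.** For $n\in\mathbb R$ let $\operatorname{osc}_ng$ be the essential supremum of $|g(x)-g(y)|$ over $|x-y|\le e^{-n}$. With $m(n)=(1+n_+)^2e^{-n_+^\beta}$, define

$$\|g\|_D=\|g\|_\infty+\int_0^\infty\operatorname{osc}_ng\,dn,\qquad \|g\|_*=\sup_n\frac{\operatorname{osc}_ng}{m(n)} .$$

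The Biot–Savart kernel and its mollifications satisfy $|\nabla^j\mathcal K(y)|\le C|y|^{-1-j}$ for $j\le2$. If $u=\mathcal Kg$ and $\|g\|_D<\infty$, then $u\in C^1$ and $\|\nabla u\|_\infty\le C\|g\|_D$.

The Littlewood–Paley block of $\nabla u$ at frequency $e^j$ is bounded by $C\operatorname{osc}_jg$. Splitting at frequency $e^n$, $n\ge1$, therefore gives

$$\begin{aligned}\|\nabla u\|_\infty&\le Ce^n\|u\|_\infty+C\|g\|_*\,n^3e^{-n^\beta},\\ |\nabla u(x)-\nabla u(y)|&\le Ce^n|x-y|\,\|\nabla u\|_\infty+C\|g\|_*\,n^3e^{-n^\beta}.\end{aligned}\tag{2}$$

Say that a map $Y$ has *type* $(\lambda,\gamma)$ if $|Yx-Yy|\le e^\lambda|x-y|^\gamma$, where $\lambda\ge0$ and $0<\gamma\le1$. Then $\operatorname{osc}_n(g\circ Y)\le\operatorname{osc}_{\gamma n-\lambda}g$. Hence

$$\|g\circ Y\|_D\le\gamma^{-1}\big(\|g\|_D+2\lambda\|g\|_\infty\big),\qquad \|g\circ Y\|_*\le e^{\lambda^\beta}\|g\|_*\ \text{ if }\gamma=1.\tag{3}$$

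Let $X_{s,t}$ be the area-preserving flow of $u$. Both $X_{s,t}$ and its inverse have each of the types

$$\Big(C,\ \exp\big(-C\textstyle\int_s^t\|\omega\|_\infty\big)\Big)\qquad\text{and}\qquad\Big(\textstyle\int_s^t\|\nabla u\|_\infty,\ 1\Big).\tag{4}$$

The first is Yudovich's estimate [MB, Ch. 8].

**Solutions.** A solution is an adapted distributional solution of (1) that is continuous in $H^{-1}$ and locally bounded in $L^\infty$. Yudovich's energy argument gives pathwise uniqueness. It also gives stability in $C([0,t];H^{-1})$, among uniformly bounded solutions, with respect to the datum in $H^{-1}$ and the path $W$ in $C([0,t];L^4)$.

Existence for smooth noise is classical; see [BF, §2.3]. For general $W$, truncate the Fourier series. Lemma 4 below is uniform in the truncation, so stability makes the truncated solutions converge in probability to a solution. Solutions form a Markov process. They depend continuously in probability on data that converge in $H^{-1}$ and stay bounded in $L^\infty$.

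We use the Lagrangian formula

$$\omega_t\circ X_{s,t}=e^{-\alpha(t-s)}(\omega_s+F_{s,t}),\qquad F_{s,t}(x)=\int_s^te^{\alpha(r-s)}\big[f(X_{s,r}x)\,dr+W(dr,X_{s,r}x)\big].$$

To justify it, note that $F$ is continuous by Lemma 3. By Itô's formula, the function defined by this formula solves the linear equation with velocity $u$, and bounded solutions of that equation are unique. Iterating over integer times $j$ gives

$$\omega_t=e^{-\alpha t}\omega_0\circ X_{0,t}^{-1}+\sum_{0\le j\le t}e^{-\alpha(t-j)}F_{j,t\wedge(j+1)}\circ X_{j,t}^{-1}.\tag{5}$$

**Controls.** Let $|\cdot|_q$ be the Cameron–Martin norm of $W_1$. A *control* is an adapted process $h$, and its *cost* is $\int_0^\infty|h_t|_q^2\,dt$. The controlled solution is the one driven by $W+\int h\,dt$. Suppose the cost is at most $\kappa$ almost surely. By Girsanov's theorem, the controlled and uncontrolled path laws from the same datum satisfy

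$$P^h(\mathcal A)\le\big(e^\kappa P(\mathcal A)\big)^{1/2},\qquad|P^h(\mathcal A)-P(\mathcal A)|\le\sqrt\kappa.\tag{6}$$

## 3. Uniform regularity for any friction

This section uses only (U).

**Lemma 3.** *Let $0<\ell\le1$, and let $\tau\le\ell$ be a stopping time. Let $Y_r$ be adapted maps, continuous in $r$, of a deterministic type $(\lambda,\gamma)$ for $r\le\tau$. Then*

$$F_t(x)=\int_0^{t\wedge\tau}e^{\alpha r}\big[f(Y_rx)\,dr+W(dr,Y_rx)\big]$$

*has a continuous version. There is a random variable $\Gamma$ with $\mathbb Ee^{c\Gamma^2}\le2$ such that, for all $t$ and $n$,*

$$\|F_t\|_\infty\le P\,\Gamma,\qquad\operatorname{osc}_nF_t\le P\,\Gamma\,m(\gamma n-\lambda),\qquad P=\sqrt\ell\,\Big(\frac{1+\lambda}\gamma\Big)^2 .$$

*Proof.* Put $d(n)=(1+n_+)^{1/2}e^{-n_+^\beta}$. Summing (U) over the shells $|k|\sim e^j$ gives

$$\sum_kq_k^2\min(1,|k|e^{-n})^2\le Cd(n)^2 .$$

So if $|x-y|\le Ce^{-j}$, the martingale part of $F_t(x)-F_t(y)$ has quadratic variation at most $C\ell\,d(\gamma j-\lambda)^2$. The drift part is at most $C\ell\,d(\gamma j-\lambda)$.

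Apply the exponential martingale inequality and a union bound to the $O(e^{2j})$ neighbouring pairs in $e^{-j}$-nets, $j\ge0$. This gives one $\Gamma$ with Gaussian tails such that all these increments are at most $\sqrt\ell\,\Gamma\sqrt{1+j}\,d(\gamma j-\lambda)$ for all $t$. The values on the coarsest net are bounded in the same way. Now chain over $j\ge n_+$, using $1+j\le\gamma^{-1}(1+\lambda)(1+(\gamma j-\lambda)_+)$. ∎

Taking suprema over $t\in[j,j+1]$, set

$$\Omega_j=\sup\|\omega_t\|_\infty,\qquad U_j=\sup\|F_{j,t}\|_\infty,\qquad Z_j=\sup Z(\omega_t),$$

where $Z(g)=1+\|g\|_D+\log(1+\|g\|_*)$.

**Lemma 4.** *For every $\omega_0\in L_0^\infty$ and $j\ge0$,*

$$\mathbb E\exp(c\,\Omega_j^2+c\,U_j^2)\le C\exp\big(e^{-\alpha j}\|\omega_0\|_\infty^2\big).$$

*Proof.* Given $y>0$, let $R=\lceil\|\omega_0\|_\infty+y\rceil$, and stop when $\|F_{0,t}\|_\infty$ reaches $y$. Until then $\|\omega_t\|_\infty\le R$.

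Divide $[0,1]$ into $R$ equal intervals. By (4), the flow on each has a type independent of $R$. Applying Lemma 3 conditionally on each interval bounds the stopped process by $CR^{-1/2}\sum_{l\le R}\Gamma_l\le C(\sum_{l\le R}\Gamma_l^2)^{1/2}$. Thus $\mathbb P(U_0>y)\le2^Re^{-cy^2}$, and after decreasing $c$,

$$\mathbb Ee^{cU_0^2}\le C\,2^{\|\omega_0\|_\infty}.$$

Since $\|\omega_1\|_\infty^2\le e^{-3\alpha/2}\|\omega_0\|_\infty^2+CU_0^2$, for a small $c'>0$ we obtain

$$\mathbb E\exp(c'\|\omega_1\|_\infty^2)\le C\exp(c'e^{-\alpha}\|\omega_0\|_\infty^2).$$

Iterate this using the Markov property and Jensen's inequality. Finally use $\Omega_j\le\|\omega_j\|_\infty+U_j$. ∎

**Proposition 5.** *There is an invariant measure $\mu$ such that $\mathbb E_\mu Z_0^p\le C_p$ for every $p<\infty$.*

*Proof.* Start from $\omega_0=0$. Let $D_j$, $V_j$ and $V_j^*$ be the suprema over $[j,j+1]$ of $\|\omega_t\|_D$, $\|F_{j,t}\|_D$ and $\|F_{j,t}\|_*$.

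On $\{\Omega_j\le R\}$, Lemma 3 and (4) give $V_j\le Ce^{CR}\Gamma_R$, where $\Gamma_R$ has uniform Gaussian tails. Summing over integers $R$ and using Lemma 4 shows that $V_j$ has all moments, uniformly in $j$.

Let $t\in[n,n+1]$, and consider the term $j=n-i$ in (5). By (3) and the two types in (4), its $D$-norm is bounded by each of

$$Ce^{-\alpha i}V_{n-i}\exp\Big(C\sum_{l=n-i}^n\Omega_l\Big),\qquad e^{-\alpha i}\Big(V_{n-i}+CU_{n-i}\sum_{l=n-i}^nD_l\Big).$$

The first bound shows that each $D_n$ has all moments.

Choose $i_0$ with $C\sum_{i\ge i_0}(i+1)e^{-\alpha i/2}\le\frac12$. Use the second bound when $i\ge i_0$ and $U_{n-i}\le e^{\alpha i/2}$, and the first bound otherwise. This gives

$$D_n\le\Xi_n+C\sum_{i_0\le i\le n}e^{-\alpha i/2}\sum_{l=n-i}^nD_l,$$

where

$$\Xi_n=C\sum_{i\le n}e^{-\alpha i}V_{n-i}\Big[1+\exp\Big(C\sum_{l=n-i}^n\Omega_l\Big)\mathbf 1_{\{i<i_0\text{ or }U_{n-i}>e^{\alpha i/2}\}}\Big].$$

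By Lemma 4, the exponential has $L^p(\mathbb P)$ norm at most $e^{C_p(i+1)^2}$, whereas $\mathbb P(U_{n-i}>e^{\alpha i/2})\le C\exp(-ce^{\alpha i})$. Hölder's inequality gives $\sup_n\|\Xi_n\|_{L^p}\le C_p$. By the choice of $i_0$,

$$\max_{l\le n}\|D_l\|_{L^p}\le C_p+\tfrac12\max_{l\le n}\|D_l\|_{L^p}.$$

So the moments of $D_n$ are bounded uniformly in $n$.

Next apply Lemma 3 on $\{D_j\le R\}$ with type $(CR,1)$. It shows that $\log(e+V_j^*)$ has uniformly bounded moments. Fix $b\in(0,1)$ with $b':=\max(b,(1+b)\beta)<1$. Then

$$H=\max_{i\le n}\,(i+1)^{-b}\big(D_{n-i}+\log(e+V^*_{n-i})\big)$$

also has uniformly bounded moments. By (3) and (5), for $t\in[n,n+1]$,

$$\|\omega_t\|_*\le\sum_{i\ge0}\exp\big(-\alpha i+CH(i+1)^{b'}\big)\le\exp\big(CH^{1/(1-b')}\big).$$

Hence $\sup_n\mathbb EZ_n^p\le C_p$.

The time averages of the laws of $\omega_t$ are therefore tight in $C(\mathbb T^2)$. By the Krylov–Bogoliubov argument, any limit point $\mu$ is invariant. The moment bounds pass to the limit because $Z_0$ is lower semicontinuous on $C([0,1];H^{-1})$. ∎

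For general bounded data we need only the following weaker statement.

**Lemma 6.** *Given $\eta,p>0$, there is $n$ such that the indicators $I_j=\mathbf 1\{\sup_{t\in[j,j+1]}\operatorname{osc}_n\omega_t>\eta\}$ have the following properties.*

*(a) For each $\omega_0$, $\mathbb P(I_j=1)\le p$ for all large $j$.*

*(b) For each $R$ there is $C_1$ such that, if $\|\omega_0\|_\infty\le R$, then with probability at least $0.99$ we have $\sum_{j<L}I_j\le pL+C_1$ for all $L$.*

*Proof.* By Lemma 4, choose $R'$ so that $\mathbb P(\|\omega_j\|_\infty>R')\le p/4$ whenever $\|\omega_0\|_\infty^2\le e^{\alpha j}$. Choose an integer $l$ with $2e^{-\alpha l}R'\le\eta/2$.

For data bounded by $R'$, Lemmas 3 and 4 and (4) show that $\operatorname{osc}_n$ of the sum in (5) tends to zero in probability as $n\to\infty$. The convergence is uniform in the datum and holds for the supremum over $t\le l+1$. So for some $n$, $\mathbb P(I_l=1)\le p/4$ for all such data. By the Markov property,

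$$\mathbb P(I_{j+i}=1\mid\mathcal F_j)\le p/2\qquad\text{if }i\ge l\text{ and }\|\omega_j\|_\infty^2\le e^{\alpha(i-l)}.$$

This proves (a).

For (b), take $L$ large and $i=\lfloor\sqrt L\rfloor$. The condition on $\omega_j$ holds for all $j<L$, except with probability $O(Le^{-\alpha i})$. Along each residue class of $j$ modulo $i+1$, the variables $I_{j+i}-\mathbb E[I_{j+i}\mid\mathcal F_j]$ are bounded martingale differences. Azuma's inequality then gives $\mathbb P(\sum_{j<L}I_j>pL)\le C'e^{-c'\sqrt L}$, uniformly in the datum. This bound is summable in $L$, and (b) follows. ∎

## 4. The inverse square moment of the Jacobian

For $M\ge1$ and an integer $T$, let

$$G=G_{M,T}=\Big\{\sum_{j<T}Z_j^2\le MT\Big\}.$$

For $x\in\mathbb T^2$ and a unit vector $v$, write $v_t=DX_{0,t}(x)v$.

**Proposition 7.** *Given $M\ge1$ and $\varepsilon>0$, there is $T_0$, and for each integer $T\ge T_0$ there is $N_1$, such that under $(\mathrm L_{N_1})$*

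$$\mathbb E\big[\mathbf 1_G\,|v_T|^{-2}\big]\le e^{6\varepsilon T}\qquad\text{for all }\omega_0,\ x,\ v .$$

We deduce this from a small-ball estimate.

**Lemma 8.** *With the same quantifiers, let $1\le T'\le T$ be an integer and let $s\ge0$. The event*

$$E=\Big\{\sum_{j<T'}Z_j^2\le MT,\quad|v_j|\le e^{-\varepsilon j}\ \text{ for }j=0,\dots,T',\quad|v_{T'}|^2\le e^{-sT}\Big\}$$

*has probability at most $e^{-(s-3\varepsilon)T}$. It is empty if $s>s_*:=C\sqrt M$.*

*Proof.* The last assertion holds because $\int_0^{T'}\|\nabla u\|_\infty\le C\sqrt M\,T$ on $E$. So assume $3\varepsilon<s\le s_*$.

In this proof constants may also depend on $M$ and $\varepsilon$, and $T$ is large. We write $a\lessapprox b$ for $a\le e^{o(T)}b$, uniformly in $\omega_0,x,v,s,T'$ and in the forcing. On $E$ we have $Z_j\le\sqrt{MT}$. Thus for $t\le T'$,

$$\|\omega_t\|_D+\|\omega_t\|_*\lessapprox1,\qquad\int_0^{T'}\|\omega_r\|_D\,dr\le CT,\qquad|v_t|\lessapprox e^{-\varepsilon t}.\tag{7}$$

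By Cauchy–Schwarz, we can fix $\eta\in(0,\frac16)$, depending on $M$ and $\varepsilon$, such that on $E$

$$\exp\int_0^{t_1}\|\nabla u\|_\infty\,dt\le\Lambda:=e^{\varepsilon T/100},\qquad t_1=\min(T',\lceil\eta T\rceil).$$

Put $\sigma=2\varepsilon\eta$ and $I=\lfloor(s-\varepsilon)/\sigma\rfloor$. Note that $I$ is bounded independently of $T$. For $0\le i\le I$ define amplitudes and frequencies by

$$\rho_i=e^{-(\varepsilon+i\sigma)T},\qquad(\log K_i)^\beta=\log(1/\rho_i).$$

Then $\rho_I\ge e^{-sT}$, so $K_i\le N_1:=\exp((s_*T)^{1/\beta})$. Since $\beta<1$, we have $T=o(\log K_i)$, while $\log K_i\lessapprox1$.

**Step 1: the particle frame.** Let $x_t=X_{0,t}(x)$. For the rest of the proof, replace $\omega_t$ and $u_t$ by their translates $\omega_t(x_t+\cdot)$ and $u_t(x_t+\cdot)$. They satisfy

$$d\omega+\big((u-u(0))\cdot\nabla\omega+\alpha\omega\big)dt=f(x_t+\cdot)\,dt+d\widetilde W,\qquad\dot v_t=\nabla u_t(0)\,v_t,$$

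where $\widetilde W_t=\int_0^tW(dr,x_r+\cdot)$. Each pair $(dB_k,dB'_k)$ undergoes an adapted rotation. By Lévy's theorem, $\widetilde W$ has the law of $W$.

Take $\Phi(y)=\int\widehat\Phi(\xi)e^{i\xi\cdot y}d\xi$, with $\widehat\Phi$ smooth, nonnegative, radial, of integral one, and supported in $\frac12<|\xi|<1$. Define

$$\phi_i(y)=\sum_{l\in\mathbb Z^2}\Phi\big(K_i(y+2\pi l)\big)=K_i^{-2}\sum_{k\in\mathbb Z^2}\widehat\Phi(k/K_i)\cos k\cdot y .$$

These functions have disjoint Fourier supports. On the $i$-th support, $q_k\asymp\rho_i/K_i$, so $|\phi_i|_q\asymp1/\rho_i$. Gaussian orthogonal decomposition gives

$$\widetilde W_t=(t\wedge1)\sum_{i<I}\zeta_i\phi_i+W_t^\perp .$$

Here $W^\perp,\zeta_0,\dots,\zeta_{I-1}$ are independent, and $\zeta_i$ is centred Gaussian with standard deviation $\asymp\rho_i$.

Let $E'$ be the part of $E$ on which the equations hold and $|\zeta_i|\le T\rho_i$ for all $i$. Then $\mathbb P(E\setminus E')\le Ce^{-cT^2}$.

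> **Claim.** If two sample paths in $E'$ have the same $W^\perp$ and the same $\zeta_0,\dots,\zeta_{i-1}$, then $|\zeta_i'-\zeta_i|\lessapprox\rho_{i+1}$.

The Claim implies the lemma. The image of $E'$ under $(W^\perp,\zeta)$ is an analytic set, hence measurable. Fix $W^\perp$. Given $\zeta_0,\dots,\zeta_{i-1}$, the coordinate $\zeta_i$ is confined to an interval of probability $\lessapprox\rho_{i+1}/\rho_i$. By Fubini's theorem,

$$\mathbb P(E')\lessapprox\prod_{i<I}\frac{\rho_{i+1}}{\rho_i}\le e^{-(s-\varepsilon-\sigma)T},$$

and $\sigma\le\varepsilon/3$.

The Claim itself is deterministic. Mark the second path by primes, and put

$$\rho=\rho_i,\quad K=K_i,\quad z_j=\zeta_j'-\zeta_j,\quad\theta=\omega'-\omega,\quad w=\mathcal K\theta .$$

Then $|z_j|\lessapprox\rho_j$, $\Lambda\le\rho^{-1/100}$ and $\rho^{4/3}\le\rho_{i+1}$. The difference of the two forces is

$$g_t=\mathbf 1_{t\le1}\sum_{j\ge i}z_j\phi_j+\tilde f_t,\qquad\tilde f_t=f(x'_t+\cdot)-f(x_t+\cdot).$$

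Since $\dot x'_t-\dot x_t=w_t(0)$, we have $\|\tilde f_t\|_{C^1}\le C\int_0^t\|w_r\|_\infty dr$.

Let $Y_{r,t}$ be the flow of $u-u(0)$, which fixes the origin. Subtract the two equations and test against $\psi\circ Y_{r,t}$, with $\psi$ smooth. Since $\theta_0=0$, for any constants $c_r$ we get

$$\langle\theta_t,\psi\rangle=\int_0^te^{-\alpha(t-r)}\Big[\langle g_r\circ Y_{r,t}^{-1},\psi\rangle+\int(\omega_r'-c_r)\,(w_r-w_r(0))\cdot\nabla(\psi\circ Y_{r,t})\,dy\Big]dr.\tag{8}$$

**Step 2: a bound for all $t\le T'$.** Let $L_{r,t}=\exp\int_r^t\|\nabla u\|_\infty$. In (8), take $\psi$ to be a mollification of $\mathcal K(y_1-\cdot)$. Take $c_r=\omega_r'(y_0)$, where $y_0=Y_{r,t}^{-1}y_1$. Then

$$|\nabla(\psi\circ Y_{r,t})(y)|\le CL_{r,t}^3\,|y-y_0|^{-2}.$$

So the inner integral in (8) is at most $CL_{r,t}^3\|\omega_r'\|_D\|w_r\|_\infty$.

For the source term use $\|\mathcal Kg\|_\infty\le C\|g\|_1^{1/2}\|g\|_\infty^{1/2}$ and $\|\phi_j\|_1\le CK_j^{-2}$. This gives

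$$\|w_t\|_\infty\le\frac CK+C\int_0^tL_{r,t}^3\big(1+\|\omega_r'\|_D\big)\|w_r\|_\infty\,dr .$$

Apply Gronwall's inequality to $L_{0,t}^{-3}\|w_t\|_\infty$ and use (7). Then apply the first line of (2) with $n=\log K-C'T$, for a large constant $C'$. Since $n^\beta=\log(1/\rho)-o(T)$, we obtain

$$\|w_t\|_\infty\le K^{-1}e^{CT},\qquad\|\nabla w_t\|_\infty\lessapprox\rho\qquad(t\le T').\tag{9}$$

**Step 3: the leading term for $t\le t_1$.** For $B\in SL_2(\mathbb R)$ set

$$H(B)=\frac1{2\pi}\int_{S^1}\frac{B^{\mathsf T}\xi\otimes B^{\mathsf T}\xi}{|B^{\mathsf T}\xi|^2}\,d\xi,\qquad\text{so that}\quad\tfrac12\|B\|^{-4}\,\mathrm{Id}\le H(B)\le\mathrm{Id}.$$

We show that for $t\le t_1$,

$$\big|\nabla w_t(0)-z_iJH_t\big|\lessapprox\rho_{i+1},\qquad H_t=\int_0^{t\wedge1}e^{-\alpha(t-r)}H\big(DY_{r,t}(0)^{-1}\big)\,dr.\tag{10}$$

In (8), take $\psi$ to be a mollification of $y\mapsto\nabla\mathcal K(-y)$, and take $c_r=\omega_r'(0)$. The inner integral is at most

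$$C\Lambda^4\int|\omega_r'(y)-\omega_r'(0)|\,|w_r(y)-w_r(0)|\,|y|^{-3}\,dy .$$

By (7) and (9), the region $|y|\le K^{-1/2}$ contributes

$$\lessapprox\Lambda^4\rho\int_{\frac12\log K}^\infty m(n)\,dn\lessapprox\Lambda^4\rho^{3/2}\le\rho^{4/3}.$$

The rest of the torus contributes at most $K^{-1/2}e^{CT}$, which is smaller.

It remains to evaluate $\nabla\mathcal K(g_r\circ Y)(0)$, where $Y=Y_{r,t}^{-1}$. The term $\tilde f_r$ contributes at most $K^{-1}e^{CT}$. Each $j>i$ contributes $\lessapprox\rho_{i+1}$, because $\|\phi_j\circ Y\|_D\le C(\log K_j+T)$ by (3).

For $j=i$, let $B=DY(0)$. Use the variational equation for $DY$ and the second line of (2) with $n=\frac12\log K$. For $|y|\le K^{-2/3}$ they give $|DY(y)-B|\lessapprox\Lambda\rho^{1/2}$, and hence $|Yy-By|\le\rho^{2/5}|y|$. Since $|By|\ge|y|/\Lambda$, it follows that on this disc

$$|\Phi(KYy)-\Phi(KBy)|\le C\rho^{2/5}K|y|\,(1+K|y|/\Lambda)^{-2}.$$

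The integral of the right side against $|y|^{-2}dy$ is at most $C\Lambda\rho^{2/5}\le\rho^{1/3}$.

The other errors in replacing $\phi_i\circ Y$ on the torus by $\Phi(KB\,\cdot)$ on the plane are $O(K^{-1})$. Indeed, the periodization and the region $|y|>K^{-2/3}$ are negligible by the rapid decay of $\Phi$. The periodic and planar kernels differ by a smooth function near the origin, and both functions have $L^1$ norm $O(K^{-2})$.

On the plane, the Fourier transform gives $\nabla^2\Delta^{-1}[\Phi(KB\,\cdot)](0)=H(B)$. Thus

$$\nabla\mathcal K(\phi_i\circ Y)(0)=JH(B)+O(\rho^{1/3}).$$

Since $|z_i|\lessapprox\rho$, this proves (10).

**Step 4: the Wronskian.** The matrix $\nabla u_t(0)$ is traceless and $v_0=v_0'$. Therefore

$$Jv_{T'}\cdot v'_{T'}=\int_0^{T'}Jv_t\cdot\nabla w_t(0)\,v'_t\,dt .$$

Both paths lie in $E$, so the left side is at most $e^{-sT}\le\rho_{i+1}$ in absolute value. By (7) and (9), the integral over $[t_1,T']$ is $\lessapprox\rho e^{-2\varepsilon\eta T}=\rho_{i+1}$ in absolute value.

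On $[0,t_1]$, (9) gives $|v_t'-v_t|\lessapprox\Lambda\rho\le\rho^{1/3}$. Inserting (10), we find

$$|z_i|\int_0^{t_1}v_t\cdot H_tv_t\,dt\lessapprox\rho_{i+1}.$$

The integrand is nonnegative. Its integral over $[0,1]$ is at least $e^{-CZ_0}\ge e^{-o(T)}$. Hence $|z_i|\lessapprox\rho_{i+1}$, which is the Claim. ∎

*Proof of Proposition 7.* On $G$, let $\tau\in\{0,\dots,T\}$ maximize $e^{\varepsilon j}|v_j|$. Then $|v_\tau|\ge e^{-\varepsilon T}$, and $|v_{\tau+j}|\le e^{-\varepsilon j}|v_\tau|$ for $0\le j\le T-\tau$.

For each possible value $j_0$ of $\tau$, condition on $\mathcal F_{j_0}$. Apply Lemma 8 with $T'=T-j_0$ to the data $(\omega_{j_0},X_{0,j_0}x,v_{j_0}/|v_{j_0}|)$. This gives

$$\mathbb P\big(G,\ \tau=j_0,\ |v_\tau|^2/|v_T|^2\ge y\big)\le e^{3\varepsilon T}/y\qquad(y>1).$$

The probability vanishes for $y>e^{s_*T}$, and also when $j_0=T$. Integrating in $y$ and summing over $j_0$,

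$$\mathbb E\big[\mathbf 1_G|v_T|^{-2}\big]\le e^{2\varepsilon T}(T+1)\big(1+s_*Te^{3\varepsilon T}\big)\le e^{6\varepsilon T}$$

for large $T$. ∎

**Corollary 9.** *In the setting of Proposition 7, there is $N_0=N_0(M,T)$ such that, for every $\omega_0$ and every deterministic $g\in L^2$ with $\Pi_{N_0}g=0$,*

$$\mathbb E\big[\mathbf 1_G\,\|g\circ X_{0,T}^{-1}\|_{-1}^2\big]\le16\,e^{6\varepsilon T}\|g\|_{-1}^2 .$$

*Proof.* Let $A(x)=DX_{0,T}(x)^{-\mathsf T}$. On $G$, the function $A$ has a deterministic bound and, by (2), a deterministic modulus of continuity. By duality, $\|g\circ X_{0,T}^{-1}\|_{-1}$ is the supremum of $\langle g,\psi\rangle$ over mean-zero $\psi$ with $\|A\nabla\psi\|_2\le1$. Such $\psi$ satisfy $\|\psi\|_{H^1}\le C_{M,T}$.

Let $\chi$ be a Dirichlet kernel with frequencies $|k|\le l$, normalized so that $\int\chi^2=1$. Then $\chi^2$ is a Fejér kernel. Put $\chi_x=\chi(\cdot-x)$ and take $N_0\ge2l$. We have $\langle g,\psi\rangle=\int\langle\chi_xg,\chi_x\psi\rangle\,dx$, and $\chi_xg$ has only frequencies above $N_0/2$. By Cauchy–Schwarz,

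$$|\langle g,\psi\rangle|^2\le\Big(\int\sum_{k\neq0}\frac{|\widehat{\chi_xg}(k)|^2}{|A(x)k|^2}\,dx\Big)\Big(\int\big\|A(x)\,\Pi^\perp_{N_0/2}\nabla(\chi_x\psi)\big\|_2^2\,dx\Big).$$

The square root of the second factor is at most

$$\Big(\iint\chi_x(y)^2\,|A(x)\nabla\psi(y)|^2\,dy\,dx\Big)^{1/2}+\frac{C_{M,T,l}}{N_0}.$$

This is at most $2$ if we choose first $l$ and then $N_0$ large.

Since $|A(x)k|=|DX_{0,T}(x)Jk|$, Proposition 7 bounds the expectation on $G$ of the first factor by

$$e^{6\varepsilon T}\sum_{k,k'}|\widehat\chi(k')|^2\,|\widehat g(k)|^2\,|k+k'|^{-2}\le4e^{6\varepsilon T}\|g\|_{-1}^2 .\qquad∎$$

## 5. Asymptotic coupling

By Lemma 4, fix $R_0$ so that, from every datum, $\omega_j$ lies in $\mathcal B=\{\|\xi\|_\infty\le R_0\}$ with probability at least $0.99$ for all large $j$. Then $\mu(\mathcal B)\ge0.99$ for the measure $\mu$ of Proposition 5. In this section $\omega$ is the stationary solution with law $\mu$, and $u$, $X$ and $Z_j$ refer to it.

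**Proposition 10.** *There are $N_*$ and $\kappa$ such that $(\mathrm L_{N_*})$ implies the following. For every $\xi\in\mathcal B$ there is a control of cost at most $\kappa$ for which the controlled solution $\omega'$ from $\xi$ satisfies*

$$\mathbb P\big(\|\omega_t'-\omega_t\|_{-1}\to0\big)\ge\tfrac34 .$$

*Proof.* The difference $\theta=\omega'-\omega$ solves

$$\partial_t\theta+u\cdot\nabla\theta+\alpha\theta+\mathcal K\theta\cdot\nabla\omega'=h.\tag{11}$$

When we pair with $\Delta^{-1}\theta$, the last term on the left vanishes. So every bounded mean-zero solution of an equation of the form (11) satisfies

$$\tfrac d{dt}\|\theta\|_{-1}\le\|\nabla u\|_\infty\|\theta\|_{-1}+\|h\|_{-1}.\tag{12}$$

**Step 1: the control on one block.** We describe the control on $[0,T]$, in terms of parameters $M,T,N_0,N_2$ chosen below. Let $\delta=\|\theta_0\|_{-1}$. Define a target $\bar\theta$ and its residual $\mathcal R$ by

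$$\bar\theta_t=e^{-\alpha t}\Big(\theta_0-\frac tT\Pi_{N_0}\theta_0\Big)\circ X_{0,t}^{-1},\qquad\mathcal R_t=-\frac{e^{-\alpha t}}T(\Pi_{N_0}\theta_0)\circ X_{0,t}^{-1}+\mathcal K\bar\theta_t\cdot\nabla\omega_t .$$

Set $h_t=\Pi_{N_2}\mathcal R_t$ as long as $\sup_{r\le t}Z(\omega_r)\le\sqrt{MT}$, and $h_t=0$ for the rest of the block. This control is adapted. With $L_t=\exp\int_0^t\|\nabla u\|_\infty$, we have

$$\|\bar\theta_t\|_{-1}\le L_t\delta,\qquad\|\mathcal R_t\|_{-1}\le(1+\|\omega_t\|_\infty)L_t\delta .$$

Under $(\mathrm L_{N_2})$ the cost of the block is therefore at most $C_{M,T,N_2}\,\delta^2$. Moreover, (12) gives

$$\sup_{t\le T}\|\theta_t\|_{-1}\le\delta\exp\Big(C_0\sum_{j<T}Z_j\Big),\tag{13}$$

where $C_0$ does not depend on $M,T,N_0,N_2$.

The error $\theta-\bar\theta$ vanishes at time $0$. It solves (11) with right side $-\Pi_{N_2}^\perp\mathcal R-\mathcal K\bar\theta\cdot\nabla\theta$ on $G$. The second term has $H^{-1}$ norm at most $\|\theta\|_\infty L_t\delta$. For the first, split $\omega$ into its mollification at scale $e^{-n}$ and a remainder. This gives

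$$\|\Pi_{N_2}^\perp\mathcal R_t\|_{-1}\le\frac{N_0}{N_2}\,\delta+\Big(\operatorname{osc}_n\omega_t+\frac{Ce^n\|\omega_t\|_\infty}{N_2}\Big)L_t\delta .$$

On $G$, the right side is an arbitrarily small multiple of $\delta$ if we take first $n$ and then $N_2$ large. By (12), there are $N_2$ and $\eta>0$, depending on $M,T,N_0$, such that

$$\|\theta_T\|_{-1}\le e^{-\alpha T}\Big(\big\|(\Pi_{N_0}^\perp\theta_0)\circ X_{0,T}^{-1}\big\|_{-1}+\delta\Big)\quad\text{on }G\cap\Big\{\sup_{t\le T}\|\theta_t\|_\infty\le3\eta\Big\}.\tag{14}$$

**Step 2: choice of parameters.** By Proposition 5 and the maximal ergodic inequality, there is a constant $M_0$ such that, with probability at least $0.99$,

$$\sum_{j<L}Z_j^2\le M_0L\qquad\text{for all }L.\tag{15}$$

Make the following choices, in order.

1. Take $p\in(0,1)$ with $\frac34\alpha p+C_0\sqrt{3M_0p}\le\alpha/16$.
2. Put $M=M_0/p$ and $\varepsilon=\alpha/12$.
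3. Take $T\ge T_0$ with $16e^{-\alpha T/2}\le p/2$.
4. Take $N_1$ from Proposition 7, $N_0$ from Corollary 9, and $N_2,\eta$ from (14).
5. Take $n_*$ from Lemma 6, applied with $\eta$ and $p/T$. Enlarge it so that $\operatorname{osc}_{n_*}\omega_t\le\eta$ on $G$ for $t\le T$.

**Step 3: coupling nearby data.** Work on an $\mathcal F_0$-event on which $\|\omega_0'\|_\infty\le4R_0$ and $\|\theta_0\|_{-1}\le\delta_*$, where $\delta_*$ is fixed below. Apply Step 1 on each block $[lT,(l+1)T]$. Switch the control off permanently if its total cost reaches $10^{-4}$. Put $\delta_l=\|\theta_{lT}\|_{-1}$.

Call block $l$ *bad* if at least one of the following holds:

- (B1) the time shift of $G$ to this block fails;
- (B2) that event holds, but $\|(\Pi_{N_0}^\perp\theta_{lT})\circ X_{lT,(l+1)T}^{-1}\|_{-1}>e^{\alpha T/2}\delta_l$;
- (B3) $\operatorname{osc}_{n_*}\omega_t'>\eta$ at some time in the block.

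Under (15), at most $pL$ of the first $L$ blocks satisfy (B1). By Corollary 9 and Markov's inequality, (B2) has conditional probability at most $p/2$ given $\mathcal F_{lT}$, so Azuma's inequality controls its frequency. The frequency of (B3) is controlled by Lemma 6(b) and (6).

Hence there is a deterministic $C_1$, independent of $\delta_*$, with the following property. Outside an event of probability at most $0.05$, (15) holds and the number $b_L$ of bad blocks among the first $L$ satisfies

$$b_L\le3pL+C_1\qquad\text{for all }L.$$

Off this exceptional event, we prove by induction that

$$\delta_L\le\delta_0\,e^{C_2-\alpha TL/8},\tag{16}$$

with $C_2\ge0$ independent of $\delta_*$.

Suppose (16) holds for all $l<L$. If $\delta_*$ is small, the cost of the first $L$ blocks is below $10^{-4}$, so the control has not been switched off. On a block $l<L$ that is not bad, (13) gives, again for small $\delta_*$,

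$$\|\theta_t\|_\infty\le\operatorname{osc}_{n_*}\theta_t+Ce^{2n_*}\|\theta_t\|_{-1}\le3\eta .$$

Then (14) yields $\delta_{l+1}\le2e^{-\alpha T/2}\delta_l\le e^{-\alpha T/4}\delta_l$. On the bad blocks use (13), Cauchy–Schwarz and (15). Altogether,

$$\delta_L\le\delta_0\exp\Big(-\frac{\alpha T}4(L-b_L)+C_0T\sqrt{M_0Lb_L}\Big).$$

By the choice of $p$, the exponent is at most

$$-\tfrac3{16}\alpha TL+\tfrac14\alpha TC_1+C_0T\sqrt{M_0C_1L}\le C_2-\tfrac18\alpha TL .$$

This fixes $C_2$, then $\delta_*$, and closes the induction.

By (13) and (15), $\|\theta_t\|_{-1}\le\delta_L\exp(C_0T\sqrt{M_0(L+1)})$ on block $L$. So $\|\theta_t\|_{-1}\to0$.

**Step 4: bringing the data close.** Let $\mathcal S$ be the Fejér operator of order $N_3$. It is a contraction on $L^\infty$, and $\|(1-\mathcal S)g\|_{-1}\le C\|g\|_2/N_3$. On the event $\{\omega_0\in\mathcal B\}$, use the control

$$h_t=\tau^{-1}\mathcal S(\omega_0-\xi),\qquad0\le t\le\tau .$$

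It satisfies $\int_0^\tau\|h\|_\infty dt\le2R_0$. By the Lagrangian formula and Lemma 3, for small $\tau$ both solutions stay bounded by $4R_0$ on $[0,\tau]$, except with probability $0.02$. This holds uniformly in $N_3$ and $\xi$.

Since $\|u\cdot\nabla\omega\|_{-1}\le C\|\omega\|_\infty^2$, we then have $\|\theta_\tau\|_{-1}\le C(N_3^{-1}+\tau)$. Choose $N_3$ and $\tau$ so that this is at most $\delta_*$, and start Step 3 at time $\tau$.

The total failure probability is at most $0.08$. With $N_*=\max(N_1,N_2,2N_3)$, the total cost is bounded by a constant $\kappa$. All parameters depend only on $\alpha,\beta,c_\pm$. ∎

## 6. Proofs of the main results

**A zero–one law.** Call a Borel set $\mathcal A\subset C([0,\infty);H^{-1})$ *saturated* if it contains both or neither of any two paths whose distance tends to zero. We claim that, for every initial distribution, a saturated set has probability $0$ or $1$.

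For each integer $n$, the event $\{\omega\in\mathcal A\}$ can be written as $\{\omega_{n+\cdot}\in\mathcal A_n\}$ with $\mathcal A_n$ saturated. Put $p_n(\xi)=\mathbb P_\xi(\mathcal A_n)$. By Lévy's zero–one law, $p_n(\omega_n)\to\mathbf 1_{\mathcal A}$ almost surely.

Suppose $0<\mathbb P(\mathcal A)<1$, and let $\eta>0$. Then for some $n$ there are $\xi,\xi'$ with $p_n(\xi)>1-\eta$ and $p_n(\xi')<\eta$. We have $p_n(\xi)=\mathbb E_\xi\,p_{n+j}(\omega_j)$, and $\omega_j\in\mathcal B$ with probability at least $0.99$ for large $j$. So, after increasing $n$, we can find $\xi,\xi'\in\mathcal B$ with $p_n(\xi)>1-2\eta$ and $p_n(\xi')<2\eta$.

Apply Proposition 10 to $\xi$ and to $\xi'$, using the same stationary solution. The two controlled paths are asymptotic to each other with probability at least $\frac12$. On that event, either the first lies outside $\mathcal A_n$ or the second lies in $\mathcal A_n$. By (6),

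$$\tfrac12\le2\,(2\eta\,e^\kappa)^{1/2}.$$

This is false for small $\eta$, which proves the claim.

*Proof of Theorem 1.* Let $\varphi$ be bounded and Lipschitz on $H^{-1}$. Suppose that $\mathbb E_{\omega_0}\varphi(\omega_{t_n})\to c$ along some sequence $t_n\to\infty$.

Work under the path law with initial distribution $\frac12(\delta_{\omega_0}+\mu)$. By weak compactness in $L^2$ and Mazur's lemma, there are finite convex combinations $\Psi_n$ of the variables $\varphi(\omega_{t_l})$, $l\ge n$, that converge almost surely. The level sets of $\Psi=\limsup\Psi_n$ are saturated, so $\Psi$ is almost surely constant. Hence

$$c=\mathbb E_{\omega_0}\Psi=\mathbb E_\mu\Psi=\int\varphi\,d\mu .$$

So the law of $\omega_t$ converges weakly to $\mu$ in the $H^{-1}$ topology. Integrating this convergence against any invariant measure proves (a).

Now let $\varphi$ be uniformly continuous in $L^\infty$. Its composition with a mollifier is continuous in $H^{-1}$. By Lemma 6(a), the $L^\infty$ error made by mollifying $\omega_t$ is small in probability for large $t$, and the same is true under $\mu$. This completes (b). Part (c) is Proposition 5. ∎

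*Proof of Corollary 2.* In (i), $(\mathrm L_N)$ holds for every $N$.

In (ii), add an independent noise with coefficients $\varepsilon Q_k\mathbf 1_{|k|\le N}$. By Lemma 3, its supremum over $[0,1]\times\mathbb T^2$ has mean $O(\varepsilon)$, uniformly in $N$. The sum satisfies (U) and $(\mathrm L_N)$ with constants $c_\pm$ independent of $N$. Take $N\ge N_*$.

For (iii), let $\omega^\nu$ be a stationary viscous solution. Itô's formula and the friction give $\mathbb E\|\omega^\nu_t\|_4^4\le C$ uniformly in $\nu$, and hence $\mathbb E\|u^\nu_t\|_\infty^4\le C$. Let $z$ be the stationary solution of $dz=(\nu\Delta-\alpha)z\,dt+dW$. Then $\sup_{t\le1}\|z_t\|_{C^1}$ has moments bounded uniformly in $\nu$. The maximum principle gives

$$\|\omega_t^\nu-z_t\|_\infty\le\int_{-\infty}^te^{-\alpha(t-r)}\big(\|f\|_\infty+\|u_r^\nu\|_\infty\|\nabla z_r\|_\infty\big)\,dr .$$

Thus $\mathbb E\sup_{t\le1}\|\omega_t^\nu\|_\infty\le C$. Together with the equation, this makes the laws of $(\omega^\nu,W)$ tight in $C([0,\infty);H^{-1})^2$. Every limit point is a stationary, locally bounded solution of (1). By pathwise uniqueness its time marginal is an invariant measure, so it equals $\mu$. ∎
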